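# Cohesive sets from weak Ramsey theorems and from the pigeonhole principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a computable coloring of pairs such that every infinite set omitting some finite pattern has jump of PA degree over $\emptyset'$. We also construct a $\Sigma^0_2$ set such that every infinite subset of it, or of its complement, has the same property. This settles three open problems. The increasing polarized Ramsey theorem for pairs is equivalent to $\mathsf{RT}^2_2$ over $\mathsf{RCA}_0$. The Erdős–Moser theorem implies the cohesiveness principle $\mathsf{COH}$ over $\mathsf{RCA}_0$. Finally, $\mathsf{COH}$ is omnisciently computably reducible to the pigeonhole principle.

## 1. Introduction

An infinite set $C$ is *cohesive* for a sequence of sets $(R_i)$ if for each $i$ it is almost contained in $R_i$ or almost disjoint from $R_i$. The principle $\mathsf{COH}$ says that every sequence has a cohesive set. Its computational content is given by the following theorem, which we state in relativized form.

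> **Jockusch–Stephan [JS].** A set $W\ge_T Z$ computes a cohesive set for every $Z$-computable sequence if and only if $W'$ has PA degree over $Z'$.

Brattka, Hendtlass and Kreuzer [BHK] proved uniform versions of this theorem. They were interested in how computability-theoretic properties, such as cohesiveness, relate to theorems of ordinary mathematics.

A central problem in this area is to determine which combinatorial theorems produce cohesive sets. Ramsey's theorem for pairs does: $\mathsf{RT}^2_2$ is equivalent to $\mathsf{COH}$ plus its stable version $\mathsf{SRT}^2_2$ ([CJS]; see [P1] for the corrected proof). But $\mathsf{SRT}^2_2$ does not imply $\mathsf{COH}$, either over $\mathsf{RCA}_0$ (Chong, Slaman and Yang [CSY]) or in $\omega$-models (Monin and Patey [MP2]). The following questions remained open; see Patey's problem list [P1].

**Question 1. Does $\mathsf{IPT}^2_2$ imply $\mathsf{RT}^2_2$?** The increasing polarized Ramsey theorem $\mathsf{IPT}^2_2$ says that for every $c:[\omega]^2\to2$ there are infinite sets $X_1,X_2$ such that $c(x,y)$ is constant for $x\in X_1$, $y\in X_2$, $x<y$. It was introduced by Dzhafarov and Hirst [DH], and lies between $\mathsf{SRT}^2_2$ and $\mathsf{RT}^2_2$ [DH, CLY].

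**Question 2. Does $\mathsf{EM}$ imply $\mathsf{COH}$?** The Erdős–Moser theorem $\mathsf{EM}$ says that every infinite tournament has an infinite transitive subtournament. Patey [P2] proved that it implies the disjunction of $\mathsf{COH}$ and the stable thin set theorem. More generally, one can ask for an infinite set omitting any given finite pattern. Mimouni and Patey [MiP] built a computable coloring for which all such sets compute a diagonally non-computable function relative to $\emptyset'$. This does not yield cohesive sets.

**Question 3. Is there a set $A$ such that every infinite subset of $A$ or of its complement has jump of PA degree over $\emptyset'$?** The relativized question asks whether $\mathsf{COH}$ is *omnisciently computably reducible* to the pigeonhole principle $\mathsf{RT}^1_2$. Dzhafarov and Patey [DP] describe it as arguably the most central question left by the $\mathsf{SRT}^2_2$ versus $\mathsf{COH}$ problem. Several results pointed to a negative answer:

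- No such $A$ is $\Delta^0_2$ [MP2].
- Every set $A$ has a non-high solution [MP1].
- No reduction can use hyperarithmetical instances and only finitely many Turing functionals [DP].

We answer all three questions positively. A *pattern* of size $m$ is an array $(p_{ij})_{1\le i<j\le m}$ of natural numbers.

**Theorem A.** *For every $Z$ there is a coloring $c:[\omega]^2\to\omega$, computable uniformly in $Z$, with the following property. Let $X_1,\dots,X_m$ be infinite sets such that $(X_1\oplus\dots\oplus X_m\oplus Z)'$ is not of PA degree over $Z'$. Then for every pattern $p$ of size $m$ there are $x_1<\dots<x_m$ with $x_i\in X_i$ and $c(x_i,x_j)=p_{ij}$ for all $i<j$.*

**Theorem B.** *For every $Z$ there is a set $A$, $\Sigma^0_2$ uniformly in $Z$, such that $(H\oplus Z)'$ has PA degree over $Z'$ for every infinite $H$ contained in $A$ or in its complement.*

**Theorem C.** $\mathsf{RCA}_0$ *proves* $\mathsf{IPT}^2_2\leftrightarrow\mathsf{RT}^2_2$ *and* $\mathsf{EM}\to\mathsf{COH}$.

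Theorems A and B are sharp. In Theorem B, $\Sigma^0_2$ cannot be replaced by $\Delta^0_2$ [MP2]. Moreover, any oracle of PA degree over $\emptyset'$ computes the jump of some solution to each computable instance of $\mathsf{RT}^2_2$ [CJS] and to each $\Sigma^0_2$ instance of $\mathsf{RT}^1_2$ [LLM]. Section 7 gives further consequences, for the thin set, free set and rainbow Ramsey theorems.

**Method.** At stage $x$ we list $\Sigma^0_2$ statements in the order in which they appear to have become true. We compare two such lists at finer and finer scales, and count how often the outcome of the comparison changes. Counting oscillations to obtain strong colorings is an idea of Todorcevic [T] from set theory. Here we show that, unless an oracle has PA jump, any recurring finite configuration that it enumerates can be split into two separated copies. Exchanging the copies changes an oscillation number by an odd amount. Since odd numbers generate $\mathbb Z/2^N$, this gives control over all oscillation numbers at once.

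## 2. Words and oscillation

A *word* is a finite sequence of distinct natural numbers, and $\alpha\sqsubseteq\beta$ means that $\alpha$ is a prefix of $\beta$. We use two operations on words.

- The *$k$-shadow* $\alpha|k$ is obtained by deleting all entries $\ge k$.
- If $e$ occurs in $\alpha$, then $\alpha[e]$ is the prefix of $\alpha$ ending with $e$. Otherwise $\alpha[e]$ is undefined.

Note that $(\alpha|l)|k=\alpha|k$ for $k\le l$, and $\alpha[e]|k=(\alpha|k)[e]$ for $e<k$. For each $k$ there are only finitely many $k$-shadows.

Let $s_k(\alpha,\beta)$ be $-1$, $0$ or $1$ according as $\alpha|k$ is lexicographically below, equal to or above $\beta|k$. A proper prefix counts as smaller. If $\alpha\ne\beta$, the sequence $s_0,s_1,\dots$ consists of finitely many zeros followed by an eventually constant sequence of nonzero signs. Let $\operatorname{first}(\alpha,\beta)$ be its first nonzero term and $\operatorname{last}(\alpha,\beta)$ its eventual value. For any two words, put
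$$\operatorname{osc}(\alpha,\beta)=\#\{k:s_k(\alpha,\beta)\,s_{k+1}(\alpha,\beta)=-1\},\qquad h(\alpha,\beta)=\lfloor \operatorname{osc}(\alpha,\beta)/2\rfloor .$$
These functions are computable. The function $\operatorname{osc}$ is symmetric, while $\operatorname{first}$ and $\operatorname{last}$ are antisymmetric. For $\alpha\neq\beta$ we have
$$(-1)^{\operatorname{osc}(\alpha,\beta)}=\operatorname{first}(\alpha,\beta)\cdot\operatorname{last}(\alpha,\beta).\tag{1}$$

**Lemma 1.** *Let $\tau,\tau'$ be words with the same last entry $e<k$, and suppose $\tau|k\ne\tau'|k$. If $\alpha\sqsupseteq\tau$ and $\beta\sqsupseteq\tau'$, then $\alpha|k\ne\beta|k$ and*
$$\operatorname{first}(\alpha,\beta)=\operatorname{first}(\alpha|k,\beta|k),\qquad \operatorname{last}(\alpha,\beta)=\operatorname{last}(\tau,\tau'),$$
$$\operatorname{osc}(\alpha,\beta)-\operatorname{osc}(\alpha|k,\beta|k)=\operatorname{osc}(\tau,\tau')-\operatorname{osc}(\tau|k,\tau'|k).$$

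*Proof.* For $l\ge k$, the words $\tau|l$ and $\tau'|l$ are distinct and both end with $e$, so neither is a prefix of the other. They are prefixes of $\alpha|l$ and $\beta|l$. Hence $s_l(\alpha,\beta)=s_l(\tau,\tau')\ne0$ for all $l\ge k$.

Also, $s_l(\alpha|k,\beta|k)$ equals $s_l(\alpha,\beta)$ for $l\le k$, and is constant from $k$ on. The assertions follow. In the last one, both sides count the sign changes at positions $l\ge k$. ∎

## 3. The splitting lemma

Fix $Z$, and let
$$K=\{2n+b: b<2\text{ and }\Phi_n^{Z'}(n)=b\}.$$
This set is $\Sigma^0_2(Z)$ and contains at most one of $2n,2n+1$. Call $W\ge_T Z$ *weak* if $W'$ is not of PA degree over $Z'$. Equivalently, $W'$ computes no function $g:\omega\to2$ such that
$$2n+b\in K\implies g(n)=b\qquad(b<2).\tag{2}$$
In particular, $K\not\le_T W'$ when $W$ is weak.

Write $e\in K\iff\exists s\,\forall t\,\theta(e,s,t)$, with $\theta$ computable uniformly in $Z$. Let $w_x(e)$ be the least $s<x$ such that $\forall t<x\ \theta(e,s,t)$, and let $w_x(e)=x$ if there is none. Define $\alpha_x$ to be the word that lists the numbers $e<x$ in increasing order of the Cantor pair $\langle e,w_x(e)\rangle$.

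**Lemma 2.** *For each $e\in K$ there is a word $\sigma_e$, all of whose entries lie in $K$, such that $\alpha_x[e]=\sigma_e$ for all large $x$.*

*Proof.* The number $w_x(i)$ is nondecreasing in $x$. If $i\in K$, it converges to the least witness $w(i)$. Otherwise it tends to infinity. Only the finitely many $i\le\langle e,w(e)\rangle$ can ever precede $e$. Those outside $K$ eventually stop doing so, and the order of the others eventually stabilizes. ∎

An *approximation* is a sequence of words $(\gamma_x)_{x\in X}$, with $X\subseteq\omega$ infinite, such that for each $e\in K$ we have $\gamma_x[e]=\sigma_e$ for almost all $x\in X$.

**Through Proposition 5, fix a weak $W$ and a $W$-computable approximation $(\gamma_x)_{x\in X}$.** We write $\operatorname{osc}(x,y)$ for $\operatorname{osc}(\gamma_x,\gamma_y)$, and similarly for $h$, $\operatorname{first}$ and $\operatorname{last}$.

A *family* is a $W$-c.e. set of tuples from $X$, of one fixed positive length, that for every $n$ contains a tuple with all coordinates greater than $n$. Infinite $W$-c.e. subsets of $X$ are families of $1$-tuples. Products of families are families, and so are projections to nonempty sets of coordinates. If a family is the union of finitely many $W$-c.e. sets, one of them is a family.

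A tuple $\bar u$ has *$e$-root* $\tau$ if $\gamma_{u_a}[e]=\tau$ for every coordinate $a$. Two families $\mathcal U,\mathcal V$ are *$(e,k)$-separated* if $e<k$ and the following hold.

- Every tuple in $\mathcal U$ or $\mathcal V$ has an $e$-root.
- For each coordinate $a$, the shadow $\gamma_{u_a}|k$ is the same for all $\bar u\in\mathcal U$. The same holds for $\mathcal V$.
- The $k$-shadow of the roots in $\mathcal U$ differs from the $k$-shadow of the roots in $\mathcal V$.

**Lemma 3 (Splitting).** *Let $\mathcal F$ be a family and let $B$ be a finite set disjoint from $K$. There is $e\notin K$ such that, for every large $k$, $\mathcal F$ has two $(e,k)$-separated subfamilies whose roots contain no element of $B$.*

*Proof.* Let $\mathcal F^e$ consist of the tuples in $\mathcal F$ that have an $e$-root containing no element of $B$. If $e\in K$, then $\mathcal F^e$ contains every tuple of $\mathcal F$ with large enough coordinates, so it is a family. The statement "$\mathcal F^e$ is not a family" is $\Sigma^0_2(W)$. If it held for every $e\notin K$, then $K$ would be $\Delta^0_2(W)$, contrary to weakness. So fix $e\notin K$ such that $\mathcal F^e$ is a family.

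Choose $W$-computably a sequence of tuples $\bar u^n\in\mathcal F^e$ with all coordinates greater than $n$. Let $\tau_n$ be the $e$-root of $\bar u^n$.

Suppose that for every $k$ the sequence $(\tau_n|k)_n$ is eventually constant. Put $g(i)=1$ if, for all large $n$, the number $2i+1$ occurs in $\tau_n$ and is not preceded by $2i$. Otherwise put $g(i)=0$. By the limit lemma, $g\le_T W'$. If $2i+b\in K$, then $\sigma_{2i+b}$ contains neither $e$ nor $2i+1-b$. It is therefore a prefix of $\tau_n$ for large $n$, and $g(i)=b$. So $g$ satisfies (2), contrary to weakness.

Hence for some $k$, and then for all larger $k$, two different values of $\tau_n|k$ occur infinitely often. These values determine two subfamilies of $\mathcal F^e$. Shrink each of them so that the $k$-shadow of every coordinate is constant. ∎

Call a pair of families $(\mathcal U,\mathcal V)$ *rigid* if for all $\bar u\in\mathcal U$, $\bar v\in\mathcal V$ and all coordinates $a,b$ we have $\gamma_{u_a}\ne\gamma_{v_b}$, and:

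- **(R1)** the numbers $\operatorname{first}(u_a,v_b)$ and $\operatorname{osc}(u_a,v_b)-\operatorname{osc}(u_1,v_1)$ depend only on $a$ and $b$;
- **(R2)** for fixed $\bar u$ and $\bar v$, the number $\operatorname{last}(u_a,v_b)$ is the same for all $a,b$.

Separated pairs are rigid by Lemma 1. Both properties are symmetric, and both pass to subfamilies and to projections.

**Corollary 4.** *Any two families $\mathcal U,\mathcal V$ have subfamilies $\mathcal U'\subseteq\mathcal U$ and $\mathcal V'\subseteq\mathcal V$ that form a rigid pair.*

*Proof.* Split $\mathcal U\times\mathcal V$ by Lemma 3. Project the first subfamily to the $\mathcal U$-coordinates and the second to the $\mathcal V$-coordinates. ∎

## 4. Proof of Theorem A

**Proposition 5.** *Let $X_1,\dots,X_m$ be infinite $W$-c.e. subsets of $X$, let $N\in\omega$, and let $r_{ij}$ be integers for $i<j$. There are $x_1<\dots<x_m$ with $x_i\in X_i$ and*
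$$h(x_i,x_j)\equiv r_{ij}\pmod{2^N}\qquad(i<j).$$

*Proof.* Let $G$ be the group of functions from the two-element subsets of $\{1,\dots,m\}$ to $\mathbb Z/2^{N+1}$. Let $E_{ij}\in G$ be the indicator function of $\{i,j\}$. For $x_1,\dots,x_m\in X$, let $o(x_1,\dots,x_m)\in G$ have entries $\operatorname{osc}(x_i,x_j)$.

Put $\Omega=\{1,\dots,m\}^m\times G$. The group $G$ acts on $\Omega$ by translating the second component. A permutation of $\{1,\dots,m\}$ acts by permuting the positions in both components.

A *system* consists of pairwise rigid families $\mathcal U_1,\dots,\mathcal U_m$, together with a label $\lambda(i,a)\in\{1,\dots,m\}$ for each coordinate $a$ of $\mathcal U_i$, such that:

- $u_a\in X_{\lambda(i,a)}$ for all $\bar u\in\mathcal U_i$;
- for each $i$, some coordinate of $\mathcal U_i$ has label $i$.

Systems exist: start from $X_1,\dots,X_m$ and apply Corollary 4 to each pair in turn.

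Given tuples $\bar u^i\in\mathcal U_i$, let $T(\bar u^1,\dots,\bar u^m)\subseteq\Omega$ be the set of all elements
$$\Big(\big(\lambda(i,a_i)\big)_{i\le m},\ o(u^1_{a_1},\dots,u^m_{a_m})\Big),$$
where $a_i$ ranges over the coordinates of $\mathcal U_i$. By (R1),
$$T(\bar u^1,\dots,\bar u^m)=S+o(u^1_1,\dots,u^m_1)\tag{3}$$
for a set $S\subseteq\Omega$ that depends only on the system. Since $\Omega$ is finite, we may fix a system for which $|S|$ is as large as possible.

**Claim.** $S+2E_{ij}=S$ for all $i<j$.

We treat $\{i,j\}=\{1,2\}$; the other cases differ only in notation. Let $\mathcal V=\mathcal U_1\times\mathcal U_2$, with all coordinates keeping their labels. By Corollary 4, shrink $\mathcal V$ and the families $\mathcal U_l$ for $l\ge3$ so that each pair $(\mathcal V,\mathcal U_l)$ is rigid. By Lemma 3, choose a rigid pair of subfamilies $\mathcal V_1,\mathcal V_2\subseteq\mathcal V$. Then $(\mathcal V_1,\mathcal V_2,\mathcal U_3,\dots,\mathcal U_m)$ is a new system.

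Pick $\bar u\bar v\in\mathcal V_1$, $\bar u'\bar v'\in\mathcal V_2$, and $\bar z^l\in\mathcal U_l$ for $l\ge3$. Let $T^+$ be the set $T$ of these tuples in the new system. By maximality, $|T^+|\le|S|$. Let $\pi$ be the transposition of $1$ and $2$, and put
$$P=o(u_1,v'_1,z^3_1,\dots,z^m_1),\qquad Q=o(v_1,u'_1,z^3_1,\dots,z^m_1).$$

Taking the first two points from $\bar u$ and $\bar v'$ shows, by (3), that $S+P\subseteq T^+$. Taking them from $\bar v$ and $\bar u'$ shows that
$$\pi S+Q=\pi\,T(\bar u',\bar v,\bar z^3,\dots,\bar z^m)\subseteq T^+.$$
Both subsets have $|S|$ elements, so they are equal. With $D=Q-P$ we get $S=\pi S+D$. Applying $\pi$ gives $\pi S=S+\pi D$, and hence
$$S=S+(D+\pi D).$$

We now compute $D+\pi D$. Clearly $D\{l,l'\}=0$ for $l,l'\ge3$. For $l\ge3$, rigidity of $(\mathcal V,\mathcal U_l)$ gives
$$D\{1,l\}=\operatorname{osc}(v_1,z^l_1)-\operatorname{osc}(u_1,z^l_1)=\operatorname{osc}(v'_1,z^l_1)-\operatorname{osc}(u'_1,z^l_1)=-D\{2,l\}.$$
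Therefore $D+\pi D=2\delta E_{12}$, where $\delta=\operatorname{osc}(v_1,u'_1)-\operatorname{osc}(u_1,v'_1)$.

Rigidity of $(\mathcal V_1,\mathcal V_2)$ gives
$$\operatorname{last}(v_1,u'_1)=\operatorname{last}(u_1,v'_1),$$
while rigidity of $(\mathcal U_1,\mathcal U_2)$ gives
$$\operatorname{first}(v_1,u'_1)=-\operatorname{first}(u'_1,v_1)=-\operatorname{first}(u_1,v'_1).$$
By (1), $\delta$ is odd. So $2\delta E_{12}$ generates the same subgroup of $G$ as $2E_{12}$. This proves the Claim.

Finally, choose $\bar u^i\in\mathcal U_i$ so that all coordinates of $\bar u^i$ are below all coordinates of $\bar u^{i+1}$. The set $T(\bar u^1,\dots,\bar u^m)$ has an element with labels $(1,\dots,m)$. By the Claim, it has such an element whose $\{i,j\}$-entry is $2r_{ij}$ or $2r_{ij}+1$ for all $i<j$. The corresponding points are as required. ∎

*Proof of Theorem A.* Let $c(x,y)$ be the exponent of the largest power of $2$ dividing $1+h(\alpha_x,\alpha_y)$. Apply Proposition 5 with $W=X_1\oplus\dots\oplus X_m\oplus Z$, the approximation $(\alpha_x)_{x\in\omega}$, any $N>\max p_{ij}$, and $r_{ij}=2^{p_{ij}}-1$. ∎

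## 5. Proof of Theorem B

We design $A$ so that large elements of $A$ with a common $e$-root, for $e\notin K$, have the same shadows. This is incompatible with the splitting lemma, so $A$ has no infinite subset computable from a weak oracle. Proposition 5 will show that $A$ nevertheless meets every such infinite set.

### 5.1 The set

List the words with all entries less than $e$ as $\rho_{e,0},\dots,\rho_{e,L_e-1}$, computably in $e$. Fix a computable sequence of integers with $N_{-1}=0$ and
$$2^{N_e}\ge16\,L_e\,2^{N_{e-1}}.\tag{4}$$

An *$e$-claim* is a pair $(\alpha,\beta)$ of distinct words, both ending with $e$, such that
$$\alpha|e=\beta|e\quad\text{and}\quad h(\alpha,\beta)\equiv i\pmod{2^{N_e}}\ \text{ for some } i<L_e.$$
Its *value* is $\rho_{e,i}$.

The $e$-claim $(\alpha,\beta)$ is *blocked by $d$* if $d\ne e$ occurs in both words and $(\alpha[d],\beta[d])$ is an active $d$-claim whose value has $\alpha|d$ as a prefix. A claim is *active* if no $d$ blocks it. This is a recursion on the length of $\alpha$, so these notions are decidable.

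A word $\beta$ ending with $e$ *captures* $x$ if $(\alpha_x[e],\beta)$ is an active $e$-claim with value $\alpha_x|e$. Define
$$A=\{x:\sigma_e\text{ captures }x\text{ for some }e\in K\}.$$
The relation "$e\in K$ and $\beta=\sigma_e$" is $\Sigma^0_2$ uniformly in $Z$, and hence so is $A$. Each $\sigma_e$ captures only finitely many numbers, because the two words of a claim are distinct.

We will twice use the following observation.

**(O)** *Suppose that $d\ne d'$ occur in both $\alpha$ and $\beta$, with $\alpha[d]|d=\beta[d]|d$ and $\alpha[d']|d'=\beta[d']|d'$. Then $d$ and $d'$ occur in the same order in $\alpha$ and $\beta$.*

Indeed, if $d<d'$, then $d$ precedes $d'$ in $\alpha$ exactly when $d$ occurs in $\alpha[d']|d'$, and likewise for $\beta$.

### 5.2 Subsets of $A$

Suppose that $H\subseteq A$ is infinite and $W=H\oplus Z$ is weak. We work with the approximation $(\alpha_x)_{x\in H}$.

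Lemma 3, applied to $H$, gives $k$ and infinite $W$-c.e. sets $X_0,X_1\subseteq H$ with $\alpha_x|k\ne\alpha_y|k$ for all $x\in X_0$ and $y\in X_1$. Applied to $X_0\times X_1$, it gives $e^*\notin K$ such that the pairs having an $e^*$-root form a family.

Choose such a pair $(x,y)$, with root $\tau$, and with $x,y$ so large that they are captured by $\sigma_d$ and $\sigma_e$, respectively, for some $d,e>\max(k,e^*)$.

The word $\alpha_x[d]|d=\sigma_d|d$ does not contain $e^*$. Since $e^*<d$, the word $\alpha_x[d]$ does not contain $e^*$ either. So $d$ occurs in $\tau$. Similarly, $e$ occurs in $\tau$. Thus $(\tau[d],\sigma_d)$ and $(\tau[e],\sigma_e)$ are active claims, with values $\alpha_x|d$ and $\alpha_y|e$.

If $d=e$, these values coincide, contradicting $\alpha_x|k\ne\alpha_y|k$.

Otherwise we may assume, by symmetry, that $d$ precedes $e$ in $\tau$. Both $\sigma_d$ and $\sigma_e$ are prefixes of $\alpha_z$ for large $z$. By (O), applied to $\tau$ and $\alpha_z$, we have $\sigma_e[d]=\sigma_d$. Since $\tau[e]|d\sqsubseteq\alpha_x|d$, the claim $(\tau[e],\sigma_e)$ is blocked by $d$. This is a contradiction.

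### 5.3 Subsets of the complement

Suppose that $H$ is infinite and disjoint from $A$, and that $W=H\oplus Z$ is weak.

**Step 1: a new approximation.** Let $H_e$ be the set of $y\in H$ such that:

- $\alpha_y[e]$ is defined;
- all entries of $\alpha_y[e]|e$ lie in $K$;
- $\alpha_y[e]$ captures no $x\in H$ with $x<y$.

This set is $W$-computable, uniformly in $e$ and $K\cap[0,e)$. If $e\in K$, it is cofinite in $H$.

Suppose $H_e$ were finite for every $e\notin K$. Then $W'$ would compute $K$ by recursion: given $K\cap[0,e)$, exactly one of the two $\Sigma^0_2(W)$ statements "$e\in K$" and "$H_e$ is finite" holds. So we can fix $e\notin K$ with $H_e$ infinite.

Let $X\subseteq H_e$ be an infinite $W$-computable set on which $\alpha_y|(e+1)$ is constant. Put $\gamma_y=\alpha_y[e]$ for $y\in X$. Then $\gamma_y|e$ is constant on $X$, and $\alpha_y|e=\rho_{e,i_0}$ for a fixed $i_0$. Since $e$ occurs in no $\sigma_d$, the sequence $(\gamma_y)_{y\in X}$ is an approximation. From now on, families, roots, and the notation $\operatorname{osc}(x,y)$ and $h(x,y)$ refer to this approximation.

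By the definition of $H_e$, we have the following.

**(∗)** *If $x<y$ are in $X$, $\gamma_x\ne\gamma_y$, and $h(x,y)\equiv i_0\pmod{2^{N_e}}$, then $(\gamma_x,\gamma_y)$ is a blocked $e$-claim.*

We will find two such claims that cannot both be blocked.

**Step 2: a family of pairs.** Let $M=2^{N_e+1}+1$. Repeated use of Lemma 3 gives $k_0>e$ and infinite $W$-c.e. sets $Y_1,\dots,Y_M\subseteq X$ such that $\gamma_x|k_0\ne\gamma_y|k_0$ whenever $x$ and $y$ come from different sets.

Apply Lemma 3 to the family of increasing tuples in $Y_1\times\dots\times Y_M$, with $B=[0,k_0)\setminus K$. We obtain $(e^*,k)$-separated subfamilies $\mathcal F_0,\mathcal F_1$ with $k\ge k_0$. Let $Y$ be the projection of $\mathcal F_1$ to its first coordinate. By (R1) and the choice of $M$, there are coordinates $a<b$ such that
$$\operatorname{osc}(u_a,y)\equiv\operatorname{osc}(u_b,y)\pmod{2^{N_e+1}}$$
for all $\bar u\in\mathcal F_0$ and $y\in Y$. Let $\mathcal P$ be the projection of $\mathcal F_0$ to these two coordinates.

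The families $\mathcal P$ and $Y$ are $(e^*,k)$-separated. After discarding tuples with a small coordinate, the following hold for all $(x_1,x_2)\in\mathcal P$ and $y\in Y$.

- **(a)** $x_1<x_2$ and $\gamma_{x_1}|k_0\ne\gamma_{x_2}|k_0$.
- **(b)** $h(x_1,y)\equiv h(x_2,y)\pmod{2^{N_e}}$.
- **(c)** The $e^*$-root of $(x_1,x_2)$ contains no element of $[0,k_0)\setminus K$.
- **(d)** $\gamma_{x_1}[d]=\gamma_{x_2}[d]=\gamma_y[d]=\sigma_d$ for all $d\in K\cap[0,k_0)$.

**Step 3: choosing the oscillation.** For $j\in\{1,2\}$ and $e<d<k$, call $(j,d)$ *visible* if $d$ occurs in both $\gamma_{x_j}$ and $\gamma_y$, and $\gamma_{x_j}[d]|k\ne\gamma_y[d]|k$. This depends only on $k$-shadows, so it does not depend on the choice of $(x_1,x_2)\in\mathcal P$ and $y\in Y$.

For visible $(j,d)$, apply Lemma 1 to the prefixes $\gamma_{x_j}[d]\sqsubseteq\gamma_{x_j}$ and $\gamma_y[d]\sqsubseteq\gamma_y$. Together with (R1), it gives a constant $\delta_{j,d}$ such that
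$$\operatorname{osc}(\gamma_{x_j}[d],\gamma_y[d])=\operatorname{osc}(x_2,y)+\delta_{j,d}.$$
Hence $h(\gamma_{x_j}[d],\gamma_y[d])-h(x_2,y)$ takes at most two values.

So for each $d$ with $e<d<k$ there are at most $4L_d$ *forbidden* residues modulo $2^{N_d}$ with the following property: if $h(x_2,y)$ avoids them, then $(\gamma_{x_j}[d],\gamma_y[d])$ is not a $d$-claim for any visible $(j,d)$. By (4), the proportion of residues modulo $2^{N_k}$ that are forbidden for some $d$ is at most
$$\sum_{d>e}4L_d\,2^{-N_d}\le\frac14\sum_{d>e}2^{-N_{d-1}}<2^{-N_e}.$$
Therefore some $r\equiv i_0\pmod{2^{N_e}}$ is not forbidden.

Apply Proposition 5 to the set of second coordinates of $\mathcal P$ and the set $Y$. We obtain $(x_1,x_2)\in\mathcal P$ and $y\in Y$ with $x_2<y$ and $h(x_2,y)\equiv r\pmod{2^{N_k}}$. Let $\tau$ be the $e^*$-root of $(x_1,x_2)$.

**Step 4: the contradiction.** By (b) and (∗), each $(\gamma_{x_j},\gamma_y)$ is an $e$-claim blocked by some $d_j$. We show that $d_j$ occurs in $\tau$ and that $d_j\ge k_0$. Write $d=d_j$, $\alpha=\gamma_{x_j}[d]$ and $\beta=\gamma_y[d]$, so that $(\alpha,\beta)$ is a $d$-claim.

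Since $\alpha\ne\beta$, (d) gives $d\notin K\cap[0,k_0)$. In particular $d>e$, because $d\ne e$ and all entries of $\gamma_y|e$ lie in $K$.

Next, $\alpha|k=\beta|k$. For $d\ge k$ this follows from $\alpha|d=\beta|d$. For $d<k$ it holds because, by the choice of $r$, the pair $(j,d)$ is not visible.

If $e^*$ occurred in $\alpha$, we would have
$$\tau|k=(\alpha|k)[e^*]=(\beta|k)[e^*]=\gamma_y[e^*]|k,$$
contradicting separation. So $d$ precedes $e^*$ in $\gamma_{x_j}$, and hence $d$ occurs in $\tau$. Now (c) gives $d\ge k_0$.

Thus $C_j=(\tau[d_j],\gamma_y[d_j])$ is an active claim whose value has $\gamma_{x_j}|d_j$ as a prefix.

If $d_1=d_2=d$, then $\gamma_{x_1}|d$ and $\gamma_{x_2}|d$ are prefixes of the same word, and both end with $e$. They are therefore equal, contradicting (a).

Otherwise suppose that $d_1$ precedes $d_2$ in $\tau$; the other case is symmetric. By (O), $d_1$ also precedes $d_2$ in $\gamma_y$. Since $\tau[d_2]|d_1\sqsubseteq\gamma_{x_1}|d_1$, the claim $C_2$ is blocked by $d_1$. But $C_2$ is active. This contradiction completes the proof of Theorem B. ∎

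## 6. Proof of Theorem C

We use the following published results.

1. Over $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$, $\mathsf{COH}$ is equivalent to the statement that any two disjoint $\Sigma^0_2$ sets are separated by a $\Delta^0_2$ set, with set parameters allowed [Bel, Theorem 3].
2. Over $\mathsf{RCA}_0$, $\mathsf{IPT}^2_2$ implies $\mathsf{SRT}^2_2$ and $\mathsf B\Sigma^0_2$ [DH, CLY], and $\mathsf{SRT}^2_2+\mathsf{COH}$ implies $\mathsf{RT}^2_2$ [CJS].
3. Over $\mathsf{RCA}_0$, $\mathsf{EM}$ implies $\mathsf B\Sigma^0_2$ [K].

**Proposition 6.** *Every model $\mathcal M$ of $\mathsf{RCA}_0+\mathsf B\Sigma^0_2+\neg\mathsf{COH}$ contains a $2$-coloring of pairs with the following property. For every standard $m$ and all infinite $X_1,\dots,X_m\in\mathcal M$, every $\{0,1\}$-valued pattern of size $m$ is realized by some $x_1<\dots<x_m$ with $x_i\in X_i$.*

*Proof.* By result 1, $\mathcal M$ has disjoint $\Sigma^0_2$-definable sets $A_0,A_1$ with no $\Delta^0_2$ separator. Use $K=\{2n+b:b<2,\ n\in A_b\}$ in Section 3. Then no $\Delta^0_2$ function satisfies (2), which is the only property of weakness used there. The sequence $(\alpha_x)$ and the coloring $h(\alpha_x,\alpha_y)\bmod2$ exist by $\Delta^0_1$ comprehension.

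Read "$W$-computable" as "in $\mathcal M$", "$W$-c.e." as "$\Sigma^0_1$-definable", and "$W'$-computable" as "$\Delta^0_2$-definable". We check that the proof of Proposition 5, with $N=1$, is valid in $\mathcal M$.

- *Section 2* concerns finite objects and needs only $\Delta^0_1$ induction.
- *Lemma 2.* Least witnesses exist by $\mathsf I\Sigma^0_1$. The limiting behavior of each $w_x(i)$ follows from $\mathsf B\Sigma^0_1$. Let $v=\langle e,w(e)\rangle$. For each $i\le v$, the number $\min(w_x(i),v+1)$ is eventually constant, and $\mathsf B\Sigma^0_2$ gives a stage that works for all these $i$.
- *Partitions of families.* Suppose a family is the union of $\mathcal M$-finitely many uniformly $\Sigma^0_1$ pieces, none of which is a family. Then $\mathsf B\Sigma^0_2$ gives a common bound for the least coordinates of all their tuples, a contradiction.
- *Lemma 3* is needed only with $B=\emptyset$. The sequence $(\bar u^n)$ exists by $\Delta^0_1$ comprehension. If at most one value of $\tau_n|k$ occurs unboundedly often, then $\tau_n|k$ is eventually constant by $\mathsf B\Sigma^0_2$. The rest of the proof is unchanged.
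- *Proposition 5.* Consider only systems whose tuples have standard length. The set $\Omega$ is a standard finite set, so we can maximize $|S|$ outside the model. The argument then uses Lemma 3 only a standard finite number of times, and needs no further induction. ∎

*Proof of Theorem C.* The coloring of Proposition 6 has no $\mathsf{IPT}^2_2$-solution in $\mathcal M$, by the case $m=2$.

It also defines a tournament: for $x<y$, put $x\to y$ if the color is $1$, and $y\to x$ otherwise. Every infinite set in $\mathcal M$ realizes the pattern $p_{12}=p_{23}=1$, $p_{13}=0$, and so contains a $3$-cycle.

Hence, over $\mathsf{RCA}_0+\mathsf B\Sigma^0_2$, each of $\mathsf{IPT}^2_2$ and $\mathsf{EM}$ implies $\mathsf{COH}$. Results 2 and 3 now give $\mathsf{IPT}^2_2\to\mathsf{RT}^2_2$ and $\mathsf{EM}\to\mathsf{COH}$ over $\mathsf{RCA}_0$. The implication $\mathsf{RT}^2_2\to\mathsf{IPT}^2_2$ is immediate. ∎

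## 7. Further consequences

We recall three more principles.

- The thin set theorem $\mathsf{TS}^n$ asks, given $f:[\omega]^n\to\omega$, for an infinite set on which $f$ omits a color.
- The free set theorem $\mathsf{FS}^2$ asks, given $f:[\omega]^2\to\omega$, for an infinite $H$ with $f(x,y)\notin H\setminus\{x,y\}$ for all $x<y$ in $H$.
- The rainbow Ramsey theorem $\mathsf{RRT}^3_2$ asks, given a coloring of triples that uses each color at most twice, for an infinite set on which it is injective.

We write $\Sigma^0_2\text{-}\mathsf{Subset}$ for the pigeonhole principle for $\Sigma^0_2$ sets.

**Corollary 7.** $\mathsf{COH}$ *is computably reducible to each of*
$$\mathsf{IPT}^2_2,\quad \mathsf{EM},\quad \mathsf{TS}^2,\quad \mathsf{FS}^2,\quad \mathsf{RRT}^3_2,\quad \Sigma^0_2\text{-}\mathsf{Subset},$$
*and to the problem of finding, for a $2$-coloring of pairs, an infinite set that omits some $\{0,1\}$-valued pattern. In particular, each of these implies $\mathsf{COH}$ in $\omega$-models.*

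*Proof.* Let $Z$ code an instance of $\mathsf{COH}$. By the Jockusch–Stephan theorem, it suffices to give an instance all of whose solutions $H$ have $(H\oplus Z)'$ of PA degree over $Z'$.

For $\Sigma^0_2\text{-}\mathsf{Subset}$, use Theorem B. For $\mathsf{TS}^2$, use the coloring $c$ of Theorem A. For $\mathsf{IPT}^2_2$, $\mathsf{EM}$ and pattern avoidance, use $\min(c,1)$.

The other two cases follow by known reductions (see [P2]). If $H$ is free for $c$ and $a\in H$, then $H\setminus\{a\}$ omits the color $a$. For $\mathsf{RRT}^3_2$, give $\{a,x,y\}$ and $\{b,x,y\}$ the same color when $a<b<x<y$ and $c(x,y)=\langle a,b\rangle$, and make no other identifications. If $H$ is a solution and $a<b$ are in $H$, then $c$ omits $\langle a,b\rangle$ on $H\cap(b,\infty)$. ∎

Combining Corollary 7 with [MP2], there is an $\omega$-model of $\mathsf{SRT}^2_2$ in which all these principles fail. Also, $\Sigma^0_2\text{-}\mathsf{Subset}$ implies $\mathsf{RT}^2_2$ in $\omega$-models. In such models it is equivalent to the Ginsburg–Sands theorem for $T_1$ spaces, which Benham et al. [BDDSV] proved equivalent to $\mathsf{COH}+\Sigma^0_2\text{-}\mathsf{Subset}$.

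**Corollary 8.** $\mathsf{COH}$ *is omnisciently computably reducible to $\mathsf{RT}^1_2$, and even to $\mathsf{TS}^1$.*

*Proof.* The first statement follows from Theorem B. For the second, fix a nonprincipal ultrafilter $U$. Put $f(x)=j$ if $\{y>x:c(x,y)=j\}\in U$, and $f(x)=0$ if there is no such $j$.

Suppose that $f$ omits $j$ on an infinite set $H$. Then $\{y>x:c(x,y)\ne j\}\in U$ for all $x\in H$. So $H\oplus Z$ computes a sequence $x_0<y_0<x_1<y_1<\cdots$ with $x_i\in H$ and $c(x_i,y_l)\ne j$ for $i\le l$. By Theorem A with $m=2$, $(H\oplus Z)'$ has PA degree over $Z'$. ∎

**Uniformity.** Let $[\mathsf{COH}]$ be the problem of finding the Turing degree of a cohesive set. Brattka, Hendtlass and Kreuzer [BHK, §13] showed that it is strongly Weihrauch equivalent to the following problem: given $\mathbf b$, find $\mathbf a$ with $\mathbf a'$ of PA degree over $\mathbf b'$. Our instances are uniform in $Z$, and $H\oplus Z$ always represents such a degree. Hence $[\mathsf{COH}]$ is Weihrauch reducible to every problem in Corollary 7. For $\Sigma^0_2\text{-}\mathsf{Subset}$ the passage to degrees is necessary, by [DP].

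**A remaining question.** For $\mathsf{TS}^2$, $\mathsf{FS}^2$, $\mathsf{RRT}^3_2$ and $\Sigma^0_2\text{-}\mathsf{Subset}$, our proofs use Proposition 5 with a modulus that can be nonstandard in a model of arithmetic. Section 6 therefore does not apply to them. We do not know whether these four principles imply $\mathsf{COH}$ over $\mathsf{RCA}_0$ without additional induction.
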